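# Online k-Edge-Connected Steiner Networks: Exact Connectivity at Polylogarithmic Cost

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the online $k$-edge-connected Steiner network problem, an $n$-vertex graph with edge costs is known from the start and terminals appear one at a time. An algorithm buys edges irrevocably, each at most once, so that every two terminals are joined by $k$ edge-disjoint paths.

We give a deterministic polynomial-time algorithm whose competitive ratio is polylogarithmic in $n$ and $k$. The best previous ratio, due to Gupta, Krishnaswamy and Ravi (2009), is linear in $k$ and requires randomization. Polylogarithmic ratios for large $k$ were known only for algorithms that provide fewer than $k$ paths.

The algorithm connects some vertices before they are requested. It selects them with an online pessimistic estimator of the kind that Bienkowski, Byrka and Jeż used for disjoint set covers. Here the estimator tracks the volumes of optimal dual solutions of minimum-cost flow problems.

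## 1 Introduction

We consider building a fault-tolerant network for a growing set of clients. An instance consists of an undirected graph $G=(V,E)$ with $n$ vertices and edge costs $c_e\ge0$, a root $r$, an integer $k$, and a set of terminals. In the *$k$-edge-connected Steiner network* problem ($k$-SN), we seek a cheapest edge set containing $k$ edge-disjoint paths from every terminal to $r$. If $r$ is one of the terminals, this is the same as asking for $k$ such paths between every two terminals.

**Online Variant.** The algorithm knows $G$, $r$ and $k$, but learns the terminals one by one. It must connect each terminal on arrival and cannot return an edge. No edge can be bought twice, so $k$ copies of a Steiner tree are not a solution.

**Our Contribution.** We give a deterministic polynomial-time algorithm Det that is $O(\log^{19}(nk))$-competitive. In a simple graph $k<n$, so this is polylogarithmic in $n$ alone. We have not optimized the exponent.

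Hajiaghayi and Seddighin [12] ask whether online survivable network design admits a polylogarithmic ratio with exact connectivity. Our result gives a positive answer for $k$-SN, which they describe as the original formulation of the problem. Their question also covers arbitrary terminal pairs and arbitrary individual requirements, and we do not resolve those cases.

### 1.1 Offline Scenario: Previous Results

Jain's iterated rounding [14] gives a 2-approximation.

**Connecting Terminals to Each Other.** A simpler method buys, for each terminal, $k$ cheapest edge-disjoint paths to the set of vertices connected earlier. When the terminals are processed in random order, this gives a logarithmic approximation [11]. Related arguments apply to single-source vertex connectivity [5, 6].

The order matters. For $k\ge2$, take vertices $r=v_0,v_1,\dots,v_p$. Join consecutive ones by $k-1$ free edges and one edge of cost 1, and add an edge $v_pr$ of cost 2. On the sequence $v_1,\dots,v_p$ the method pays $p$, whereas connecting $v_p$ first would cost at most 2 in total.

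### 1.2 Online Scenario: Previous Results

**Competitive Ratio.** Let $\mathrm{OPT}$ be the optimal offline cost. An algorithm is *$\gamma$-competitive* if its cost, or expected cost, is at most $\gamma\cdot\mathrm{OPT}$ on every input. For $k=1$, the optimal ratio is $\Theta(\log n)$ [13].

**Exact Connectivity.** Gupta, Krishnaswamy and Ravi [11] gave a randomized $\widetilde O(k\log^3n)$-competitive algorithm, which also handles arbitrary pairs. It reduces the problem to online set cover on $|E|^{O(k)}$ elements, and the logarithm of this number produces the factor $k$.

**Relaxed Connectivity.** Dehghani et al. [7] removed the factor $k$ by providing only half of the required paths. Hajiaghayi and Seddighin [12] reduced the loss in connectivity to a factor of $1+\epsilon$. Their ratio is again linear in $k$ when all $k$ paths are required.

| Source | Paths provided | Competitive ratio | Type |
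|---|---|---|---|
| [11] | $k$ | $\widetilde O(k\log^3 n)$ | randomized |
| [7] | $k/2$ | $O(\log n)$ | deterministic |
| [12] | $\lceil k/(1+\epsilon)\rceil$ | $O(\epsilon^{-1}\log^3 n)$ | randomized |
| **Theorem 7** | $k$ | $O(\log^{19}(nk))$ | deterministic |

*Table 1. Upper bounds for online $k$-SN, all measured against an optimum that provides $k$ paths.*

### 1.3 Our Technical Contribution

The example above suggests connecting vertices that have not been requested. We call them *sentinels*. Our algorithm keeps a set of connected vertices for each cost scale. When a terminal is too far from one of these sets, it raises an *alarm*, and the set receives the terminal and one sentinel.

To choose sentinels we use the scheme of Bienkowski, Byrka and Jeż [2], which extends the potential method of Alon et al. [1]:

- Define a randomized algorithm Rand and a potential $\sum_u\exp(Z_u)$. Here $Z_u$ compares the opportunities that $u$ has had with a logarithmic measure of its progress.
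- Show that every execution in which the potential stays at most $n$ is competitive.
- Show that the potential is a supermartingale, so that such an execution can be produced deterministically.

Two new difficulties arise. First, there is no fixed collection of colors by which to measure progress. We use the volume of a canonical dual solution instead. If each of two vertices regards the other as connected, their dual solutions are essentially disjoint. A random sentinel therefore shrinks the volumes on average.

Second, a useful sentinel may be too expensive, and may become affordable only just before it is requested. We charge the resulting alarms to the next higher scale. The charging uses a tour of the optimal solution that a typical dual solution crosses a constant number of times, regardless of $k$.

### 1.4 Related Work

Ratios independent of $k$ are known if edges can be duplicated [18], or if the graph is complete with metric costs [11]. They are also known for augmenting a given $k$-edge-connected spanning graph by one unit [8, 9, 17]. For vertex connectivity between arbitrary pairs, even the augmentation problem has no polylogarithmic ratio independent of $k$ [15].

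Several of our tools are standard. Flow potentials form a lattice [16], and Claim 1 below is the corresponding form of the uncrossing of minimum cuts. Lemma 9 is a packing bound of the type used in [5, 6, 11]. Our tour plays the role of a spanning path with low crossing number [4].

### 1.5 Preliminaries

We allow parallel edges and assume that costs are non-negative integers. We also assume that every terminal has $k$ edge-disjoint paths to $r$ in $G$. Let
$$h=\lceil\log_2(nk)\rceil+4,\qquad \theta=\frac1{16h},\qquad J=\{1,2,4,\dots\}\cap[1,k].$$

**Closeness.** A *root set* is a set $R\subseteq V$ containing $r$. For $v\notin R$, let $\delta_q(v,R)$ be the minimum cost of $q$ edge-disjoint paths from $v$ to $R$. The paths may have different endpoints. Let $\mu_q=\delta_q-\delta_{q-1}$, with $\mu_q=\infty$ if $q$ paths do not exist. By convexity of minimum-cost flow, $\mu_q$ is non-decreasing in $q$. We write $\delta=\delta_k$, and $\delta(v,R)=0$ for $v\in R$.

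A vertex $v$ is *$W$-close* to $R$ if $v\in R$, or if $\mu_{k-j+1}(v,R)\le W/j$ for all $j\in J$. Then
$$v\text{ is $W$-close}\ \Rightarrow\ \delta(v,R)\le hW,\qquad v\text{ is not $W$-close}\ \Rightarrow\ \delta(v,R)>W. \tag{1}$$
For the first implication, the terms $\mu_{k-a+1}$ with $j\le a<2j$ sum to at most $W$ for each $j\in J$, and $|J|\le h$. For the second, there is a $j$ such that each of the last $j$ terms exceeds $W/j$.

**Profiles.** Fix a *price* $d>0$. The *energy* of $f:V\to\mathbb R$ is
$$\mathcal E(f)=\sum_{e=xy\in E}\max\{0,\ d\,|f(x)-f(y)|-c_e\}.$$
For $v\notin R$, call $f:V\to[0,1]$ *admissible for $(v,R)$* if $f(v)=0$ and $f=1$ on $R$. The *profile* $\rho_{v,R}$ is the pointwise largest admissible function of minimum energy. It can be viewed as a truncated distance from $v$, in units of $d$. The next two claims are proved in Appendix A.

**Claim 1.** *Profiles exist and can be computed in polynomial time. Let $f=\rho_{v,R}$ and $g=\rho_{u,R'}$ have the same price. For every $y\in V$:*

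- *(a) if $R\subseteq R'$, then $f(y)\le f(u)+g(y)$;*
- *(b) $f(y)+g(y)\ge\min\{f(u),g(v)\}$.*

If $j\in J$ and $\mu_{k-j+1}(v,R)>W/j$, we call the profile $\rho_{v,R}$ at price $W/j$ a *$W$-certificate*. Such a certificate exists whenever $v$ is not $W$-close to $R$.

**Claim 2.** *Let $\rho$ be a $W$-certificate with price $d$. Let $0\le a\le b\le1$ and $f=\min\{b,\max\{a,\rho\}\}$.*

- *(a) $\mathcal E(f)\le(kd-W)(b-a)$.*
- *(b) Take $k$ edge-disjoint paths, each joining a vertex with $\rho\le a$ to a vertex with $\rho\ge b$. Those of their edges that have an endpoint with $\rho<b$ cost at least $W(b-a)$ in total.*

## 2 Our Algorithm

### 2.1 Definition of Rand

**Levels.** Let $L=\lceil2Ch^7\rceil$, where $C\ge1$ is the absolute constant of Lemma 4. Let $W_i=L^i/(2h)$, and let $I$ be the least $i\ge0$ with $W_i\ge c(E)$. Each level $i\in\{0,\dots,I\}$ has a root set $R_i$, initially $\{r\}$. The set $R_I$ never changes. Let $N_i$ be the final value of $|R_i|-1$.

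A vertex is *eligible* at level $i<I$ if it is $4hW_{i+1}$-close to the current set $R_{i+1}$. To *connect* $v$ to $R$ means to buy paths attaining $\delta(v,R)$.

**Volumes.** At a given price, define
$$\operatorname{vol}(v,R)=\sum_{y\in V}1.1^{-\lfloor\rho_{v,R}(y)/\theta\rfloor}\qquad(v\notin R).$$
This number lies in $[1,n]$. For $v\in R$ we put $\operatorname{vol}(v,R)=0$. By Claim 1(a) with $u=v$, volumes do not increase when $R$ grows.

For each *type* $(i,j)$, where $i<I$ and $j\in J$, each vertex $u$ has a counter $w^{ij}_u$, initially zero.

**Algorithm 1: Rand, on the arrival of a terminal $t$.**

For $i=I-1,\dots,0$, perform the following steps if $t$ is not $W_i$-close to $R_i$.

1. Take the least $j\in J$ with $\mu_{k-j+1}(t,R_i)>W_i/j$. We say that $t$ raises an *alarm of type $(i,j)$*. Profiles and volumes below use the price $W_i/j$.
2. Let $P$ be the set of vertices $u\notin R_i$ that are eligible at level $i$ and satisfy
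$$\rho_{t,R_i}(u)\le\theta\qquad\text{and}\qquad\operatorname{vol}(u,R_i)\ge0.9\operatorname{vol}(t,R_i).$$
3. Draw a sentinel $v\in P$ with probability proportional to $1.5^{\,w^{ij}_v}$.
4. Increase $w^{ij}_u$ by one for every $u\in P$.
5. Connect $t$ and $v$ to $R_{i+1}$, and add both to $R_i$.

After level 0, connect $t$ to $R_0$.

By (1), $t$ is $W_I$-close to $R_I$. Once level $i$ has been processed, $t$ is $W_i$-close to $R_i$. Hence $t$ is eligible at each of its alarms, so $t\in P$ and step 3 is well defined.

**Lemma 3.** *Every execution of Rand is feasible and costs at most $4h^2L\sum_iN_iW_i$.*

*Proof.* Suppose that the bought graph has $k$ edge-disjoint paths to $r$ from every vertex of $R\setminus\{r\}$, and that we connect $v$ to $R$. Consider a cut separating $v$ from $r$. Either it separates some vertex of $R$ from $r$, or all $k$ new paths cross it. In both cases it contains $k$ bought edges. Feasibility follows by induction and Menger's theorem.

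By (1), connecting a vertex eligible at level $i$ costs at most $4h^2W_{i+1}=4h^2LW_i$. The final connection of $t$ costs at most $hW_0<1$, and is therefore free. ∎

### 2.2 Constructing the Potential

Fix a type $(i,j)$. The counter $w^{ij}_u$ records the alarms at which $u$ was a candidate for the sentinel. We want each such alarm to reduce the volume of $u$ by a constant factor on average. For $u\notin R_i$, we therefore define
$$Z^{ij}_u=w^{ij}_u\ln1.5-\ln\frac{n}{\operatorname{vol}(u,R_i)},$$
with volumes taken at price $W_i/j$. The potential of this type is
$$\Phi^{ij}=\sum_{u\notin R_i}\exp(Z^{ij}_u)=\frac1n\sum_{u\in V}1.5^{\,w^{ij}_u}\operatorname{vol}(u,R_i).$$
Initially $\Phi^{ij}\le n$.

**The Event $\mathcal T$.** Let $\mathcal T$ be the event that, after every alarm, $\Phi^{ij}\le n$ holds for all types.

### 2.3 From the Potential to the Cost

The next lemma is the main part of the analysis. We prove it in Section 3.

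**Lemma 4.** *There is an absolute constant $C\ge1$, independent of the choice of $L\ge2$, such that $\mathcal T$ implies, for all $i<I$,*
$$N_i\le Ch^9\cdot\mathrm{OPT}/W_i+Ch^7N_{i+1}.$$

**Lemma 5.** *An execution satisfying $\mathcal T$ costs $O(h^{19})\cdot\mathrm{OPT}$.*

*Proof.* By Lemma 4 and the choice of $L$,
$$N_iW_i\le Ch^9\cdot\mathrm{OPT}+N_{i+1}W_{i+1}/2.$$
As $N_I=0$, downward induction gives $N_iW_i\le2Ch^9\cdot\mathrm{OPT}$ for all $i$. We split the levels into three ranges.

- If $W_i\ge\mathrm{OPT}$, then $N_i=0$ by (1), since every terminal $t$ has $\delta(t,R_i)\le\mathrm{OPT}$.
- At most $h$ levels have $\mathrm{OPT}/n<W_i<\mathrm{OPT}$.
- The levels with $W_i\le\mathrm{OPT}/n$ contribute at most $2\,\mathrm{OPT}$ to $\sum_iN_iW_i$, because $N_i\le n$.

Thus $\sum_iN_iW_i=O(h^{10})\cdot\mathrm{OPT}$, and Lemma 3 gives the bound. ∎

### 2.4 Derandomization of Rand

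We do not need to estimate the probability of $\mathcal T$. It suffices to control one alarm at a time, as the following lemma does. Its proof is in Section 4.

**Lemma 6.** *Fix any state in which an alarm of type $(i,j)$ is raised. The expectation of $\Phi^{ij}$ after the alarm is at most its value before the alarm. No other potential increases, whichever sentinel is chosen.*

Let Det be Algorithm 1 with step 3 changed to select a sentinel $v\in P$ that minimizes the resulting value of $\Phi^{ij}$.

**Theorem 7.** *Det is a deterministic polynomial-time $O(\log^{19}(nk))$-competitive algorithm for online $k$-SN.*

*Proof.* By Lemma 6, no potential increases during a run of Det. The run is thus an execution of Rand satisfying $\mathcal T$, and Lemmas 3 and 5 apply.

The number of levels is polynomial in the input length, and each level has at most $n$ alarms. An alarm requires $O(n^2)$ profile and minimum-cost flow computations. Volumes and potentials are rationals of polynomial length, so all comparisons can be made exactly. ∎

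## 3 Bounding the Number of Alarms

We now prove Lemma 4. Fix an execution satisfying $\mathcal T$ and a type $(i,j)$. Write
$$W=W_i,\quad D=4hW_{i+1},\quad N=N_{i+1},\quad\varepsilon=\frac{\theta}{4h},\quad\alpha=\frac{4\,\mathrm{OPT}}{\varepsilon W}.$$

Let $A$ be the set of terminals that raise an alarm of this type. We may assume that $A\ne\emptyset$. Then $\mathrm{OPT}>W$ by (1), so $\alpha\ge1$.

Write $t\prec u$ if the alarm of $t$ precedes that of $u$. For $t\in A$, let $\rho_t$ be the profile $\rho_{t,R_i}$ used in its alarm. It is a $W$-certificate. Since $t$ then joins $R_i$,
$$t\prec u\quad\Longrightarrow\quad\rho_u(t)=1. \tag{2}$$

**Using the Potential.** The event $\mathcal T$ enters only through the following lemma.

**Lemma 8.** *There is $U\subseteq A$ with $|A|=O(h^2)\cdot|U|$ and the following property. If $t,u\in U$, $t\prec u$ and $\rho_t(u)\le\theta$, then $u$ was not eligible at the alarm of $t$.*

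*Proof.* Let $m_u\in[1,n]$ be the volume of $u$ at the start of its own alarm. Divide $A$ into $O(h)$ classes, within which these numbers differ by a factor of at most $10/9$.

Say that $t\prec u$ are *in conflict* if they are in the same class, $\rho_t(u)\le\theta$, and $u$ was eligible at the alarm of $t$. At that alarm, $u$ was outside $R_i$ and had volume at least $m_u\ge0.9\,m_t$. Hence $u$ belonged to $P$, and its counter was increased.

Just before the alarm of $u$, its volume is at least 1. So $\mathcal T$ gives $1.5^{\,w^{ij}_u}\le n^2$, and thus $w^{ij}_u\le4h$. Each vertex is therefore in conflict with at most $4h$ earlier ones. Greedy coloring in the order $\prec$ divides each class into $4h+1$ conflict-free parts. Let $U$ be the largest of all these parts. ∎

**Separated Certificates.** Terminals whose certificates avoid one another can be charged to the optimum.

**Lemma 9.** *If $X\subseteq A$ and $\rho_t(u)>\varepsilon$ for all distinct $t,u\in X$, then $|X|\le\alpha$.*

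*Proof.* By Claim 1(b), the sets $S_t=\{y:\rho_t(y)<\varepsilon/2\}$ for $t\in X$ are disjoint. The optimal solution contains $k$ edge-disjoint paths from $t$ to $r$. By Claim 2(b) with $a=0$ and $b=\varepsilon/2$, its edges incident to $S_t$ cost at least $\varepsilon W/2$. An edge is incident to at most two of these sets, so $|X|\cdot\varepsilon W/2\le2\,\mathrm{OPT}$. ∎

**Certificates of Ineligibility.** Let $y_1,\dots,y_N$ be the vertices added to $R_{i+1}$, in order of addition, with ties broken arbitrarily. Let $Y_s=\{r,y_1,\dots,y_s\}$. For $u\in U$, define $\tau(u)$ so that $R_{i+1}=Y_{\tau(u)}$ at the level-$i$ alarm of $u$. At that moment $u$ is $W_{i+1}$-close to $R_{i+1}$, so by (1),
$$\delta(u,Y_{\tau(u)})\le hW_{i+1}=D/4. \tag{3}$$

Let $\beta(u)$ be the largest $s<\tau(u)$ for which $u$ is not $D$-close to $Y_s$, if there is one. In that case, fix a $D$-certificate $\sigma_u$ for $(u,Y_{\beta(u)})$.

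**Lemma 10.** *Suppose that $\beta(u)$ is defined.*

- *(a) If $z\in U$ and $\tau(z)\le\beta(u)$, then $\sigma_u(z)\ge3/4$.*
- *(b) There is an index $\omega(u)$ with $\beta(u)<\omega(u)\le\tau(u)$ and $\sigma_u(y_{\omega(u)})\le1/4$.*

*Proof.* (a) We have $\sigma_u=1$ on $Y_{\tau(z)}$, so we may assume $z\notin Y_{\tau(z)}$. Apply Claim 2(b), with $a=\sigma_u(z)$ and $b=1$, to the paths from $z$ given by (3). This yields $D(1-\sigma_u(z))\le D/4$.

(b) Let $b$ be the minimum of $\sigma_u$ on $Y_{\tau(u)}$. If $u\in Y_{\tau(u)}$, then $b=0$. Otherwise, Claim 2(b) with $a=0$, applied to the paths from $u$ given by (3), yields $Db\le D/4$. The minimum is attained outside $Y_{\beta(u)}$, because $\sigma_u=1$ there. ∎

**Grouping the Terminals into Blocks.** Assign the *band* $[\varepsilon,2\varepsilon]$ to each certificate $\rho_u$ with $u\in U$, and the band $[1/2,3/4]$ to each $\sigma_u$. There are at most $2|U|$ of these certificates. A certificate with band $[a,b]$ *splits* a set $B$ if it takes on $B$ both a value at most $a$ and a value at least $b$.

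**Lemma 11.** *There are at least $|U|/(h+2)-7\alpha$ disjoint subsets of $U$, called blocks, each of size $h+2$, such that at most $48|U|$ pairs (certificate, block) are splits.*

*Proof.* Let $O$ be the optimal solution. Giving each edge of $O$ the value $1/k$ yields a feasible solution to the undirected cut relaxation of the Steiner tree problem for $U\cup\{r\}$ in $O$. For all non-negative edge weights, this relaxation has integrality gap at most 2 [10]. By the minimax theorem (see also [3]), there is a random tree in $O$ that spans $U\cup\{r\}$ and contains each edge with probability at most $2/k$.

Walk around this tree, traversing each of its edges twice. Every edge of $O$ is traversed at most $4/k$ times in expectation. Order $U$ by first visits and form $\lfloor|U|/(h+2)\rfloor$ groups of $h+2$ consecutive terminals. Each group determines a subwalk from its first to its last member, and no two subwalks share a step.

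Discard the groups whose subwalks cost more than $\varepsilon W/(2k)$. The whole walk has expected cost at most $4\,\mathrm{OPT}/k$, so at most $2\alpha$ groups are discarded in expectation. The remaining groups are the blocks.

Fix a certificate with price $d$ and band $[a,b]$, and let $f$ be its truncation to the band, as in Claim 2. The certificate does not depend on the random tree. In all cases $d\ge W/k$ and $b-a\ge\varepsilon$, so the subwalk of a block costs at most $d(b-a)/2$.

If a block is split, the terms $d|f(x)-f(y)|$ along its subwalk sum to at least $d(b-a)$. The corresponding terms of $\mathcal E(f)$ therefore sum to at least $d(b-a)/2$. Along the entire walk, the expected sum of these terms is at most
$$(4/k)\cdot\mathcal E(f)\le4d(b-a),$$
by Claim 2(a). Hence the certificate splits at most 8 blocks in expectation, and the expected number of all splits is at most $16|U|$.

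By Markov's inequality, some tree gives at most $6\alpha$ discarded groups and at most $48|U|$ splits. Since $\alpha\ge1$, the lemma follows. ∎

Fix these blocks. Call a block *forked* if it has members $t,t'$ with $\rho_t(t')>\theta$ and $\rho_{t'}(t)>\theta$. In each forked block fix such a pair, its *prongs*. Call the other blocks *linear*. We charge forked blocks to the optimum, and linear blocks to level $i+1$.

**Lemma 12.** *There are at most $10h\sqrt{\alpha|U|}$ forked blocks.*

*Proof.* Say that $t$ *encloses* a block if $\rho_t<2\varepsilon$ on all of that block. Let $\mathcal B_0$ be the set of forked blocks. Let $\mathcal B_{p+1}$ consist of those blocks of $\mathcal B_p$ in which each prong encloses some block of $\mathcal B_p$.

We first show, for $p\le h$, that a block of $\mathcal B_p$ with prongs $t,t'$ has at least $2^p$ vertices $y\in V$ with
$$\min\{\rho_t(y),\rho_{t'}(y)\}\le2\varepsilon p.$$
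For $p=0$, take $y=t$.

For the inductive step, consider a block of $\mathcal B_{p+1}$ with $p+1\le h$. Its prong $t$ encloses a block of $\mathcal B_p$. By (2), no member of the enclosed block precedes $t$, so the root sets of its prongs contain the root set of $\rho_t$. Claim 1(a) and the inductive hypothesis give $2^p$ vertices with $\rho_t\le2\varepsilon(p+1)$. The same holds for $t'$. The two sets are disjoint by Claim 1(b), as $4\varepsilon(p+1)\le\theta$. This completes the induction. Since $2^h>n$, we get $\mathcal B_h=\emptyset$.

Now fix $p<h$. From each block of $\mathcal B_p\setminus\mathcal B_{p+1}$, choose a prong that encloses no block of $\mathcal B_p$. Let $X$ be the set of chosen prongs. Join distinct $t,u\in X$ by an edge if $\rho_t(u)\le\varepsilon$ or $\rho_u(t)\le\varepsilon$.

If $\rho_t(u)\le\varepsilon$, then $\rho_t$ splits the block of $u$, because $t$ does not enclose it. Different edges give different splits, so the graph has at most $48|U|$ edges. By Lemma 9, its independence number is at most $\alpha$. Turán's theorem gives
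$$|X|^2\le\alpha\,(|X|+96|U|)\le97\alpha|U|.$$
Summing $|X|$ over the $h$ values of $p$ proves the lemma. ∎

**Lemma 13.** *There are at most $10h\sqrt{N|U|}$ linear blocks.*

*Proof.* Let $t_1\prec\dots\prec t_{h+2}$ form a linear block. By (2), we have $\rho_{t_p}(t_{p+1})\le\theta$ for each $p$. By Lemma 8, $t_{p+1}$ is not $D$-close to $Y_{\tau(t_p)}$. It is $D$-close to $Y_{\tau(t_{p+1})}$, so $\beta(t_{p+1})$ is defined, and
$$\tau(t_p)\le\beta(t_{p+1})<\omega(t_{p+1})\le\tau(t_{p+1}).$$

Let $a_p=\tau(t_p)-\tau(t_1)$. Since $a_2\ge1$ and $a_{h+2}\le n<2^h$, some $p\ge2$ satisfies $a_{p+1}\le2a_p$. Put $u=t_{p+1}$ and $z=t_1$. Then
$$\omega(u)-\beta(u)\le a_{p+1}-a_p\le a_p\le\beta(u)-\tau(z),$$
and therefore
$$\omega(u)-\tau(z)\ge2\,(\omega(u)-\beta(u)). \tag{4}$$

Label the block by the triple consisting of $\omega(u)$, the price of $\sigma_u$, and $\lfloor\log_2(\omega(u)-\beta(u))\rfloor$. There are at most $Nh^2$ labels.

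Take two blocks with the same label. Let $(u,z)$ and $(u',z')$ be their chosen pairs, and let $\omega=\omega(u)=\omega(u')$. By Lemma 10(b) and Claim 1(b) at $y_\omega$, one of $\sigma_u(u')$ and $\sigma_{u'}(u)$ is at most $1/2$. By symmetry, assume $\sigma_u(u')\le1/2$. By (4) and the equality of labels,
$$\omega-\tau(z')\ge2\,(\omega-\beta(u'))>\omega-\beta(u).$$
Thus $\tau(z')<\beta(u)$, and Lemma 10(a) gives $\sigma_u(z')\ge3/4$. So $\sigma_u$ splits the block containing $u'$ and $z'$.

Different pairs of blocks give different splits. Hence at most $48|U|$ unordered pairs of linear blocks share a label. If $M$ is the number of linear blocks, the Cauchy–Schwarz inequality gives
$$M^2\le Nh^2\,(M+96|U|)\le97Nh^2|U|.\qquad∎$$

**Proof of Lemma 4.** Lemmas 11–13 give
$$\frac{|U|}{h+2}\le7\alpha+10h\sqrt{|U|}\,\bigl(\sqrt\alpha+\sqrt N\bigr),$$
so $|U|=O(h^4(\alpha+N))$. We have $\alpha=256h^2\cdot\mathrm{OPT}/W$, and Lemma 8 yields
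$$|A|=O\bigl(h^8\cdot\mathrm{OPT}/W+h^6N\bigr).$$
Level $i$ has at most $h$ types, and each alarm adds at most two vertices to $R_i$. This proves the stated bound. None of the constants in this section depends on $L$. ∎

## 4 Controlling the Potential

It remains to prove Lemma 6. Fix an alarm of type $(i,j)$ raised by $t$. Let $R$ be the set $R_i$ before the alarm, and let $m=\operatorname{vol}(t,R)\ge1$. We write $R+v$ for $R\cup\{v\}$.

**Lemma 14.** *For all $u,v\in P$, we have $\operatorname{vol}(u,R+v)+\operatorname{vol}(v,R+u)\le1.2\,m$.*

*Proof.* If $u=v$, both volumes are zero. Otherwise let $f=\rho_{u,R+v}$ and $g=\rho_{v,R+u}$, and fix $y\in V$.

Since $f(v)=g(u)=1$, Claim 1(b) shows that one of $f(y),g(y)$ is at least $1/2$. The term of $y$ in the corresponding volume is at most $1.1^{-8h}\le2^{-h}\le1/(16n)$.

By Claim 1(a) and the definition of $P$, both $f(y)$ and $g(y)$ are at least $\rho_{t,R}(y)-\theta$. So the term of $y$ in the other volume is at most $1.1$ times its term in $m$. Summing over $y$ gives at most $1.1\,m+1/16\le1.2\,m$. ∎

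**Proof of Lemma 6.** Volumes never increase, and the only counters that change are $w^{ij}_u$ for $u\in P$. It therefore suffices to consider the terms of $n\Phi^{ij}$ indexed by $P$.

Let $x_u=1.5^{\,w^{ij}_u}$ before the alarm, and let $S=\sum_{u\in P}x_u$. By the definition of $P$, these terms initially sum to at least $0.9\,mS$. Adding $t$ to the root set can only decrease them, so their expected sum after the alarm is at most
$$\begin{aligned}
\sum_{v\in P}\frac{x_v}{S}\sum_{u\in P}1.5\,x_u\operatorname{vol}(u,R+v)
&=\frac{0.75}{S}\sum_{u,v\in P}x_ux_v\bigl(\operatorname{vol}(u,R+v)+\operatorname{vol}(v,R+u)\bigr)\\
&\le0.75\cdot1.2\,mS=0.9\,mS,
\end{aligned}$$
where the inequality is Lemma 14. ∎

## 5 Conclusions

Online $k$-SN admits a polylogarithmic competitive ratio without randomization and without any loss of connectivity. If terminals have individual requirements towards the root, running one copy of Det per value multiplies the ratio by the number of distinct values.

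A wide gap remains between our bound and the $\Omega(\log n)$ lower bound. The other main question is whether the result extends to arbitrary pairs and requirements. Our proof treats every connected vertex as a root, which keeps the energy function fixed throughout the execution. This is no longer valid when different parts of the network have different connectivities.

## References

1. N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder, J. Naor. The online set cover problem. *SIAM J. Comput.*, 2009.
2. M. Bienkowski, J. Byrka, Ł. Jeż. Online disjoint set covers: randomization is not necessary. *STACS*, 2025.
3. R. Carr, S. Vempala. Randomized metarounding. *Random Struct. Algorithms*, 2002.
4. B. Chazelle, E. Welzl. Quasi-optimal range searching in spaces of finite VC-dimension. *Discrete Comput. Geom.*, 1989.
5. C. Chekuri, N. Korula. Single-sink network design with vertex connectivity requirements. *FSTTCS*, 2008.
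6. J. Chuzhoy, S. Khanna. Algorithms for single-source vertex connectivity. *FOCS*, 2008.
7. S. Dehghani, S. Ehsani, M. Hajiaghayi, V. Liaghat, S. Seddighin. Greedy algorithms for online survivable network design. *ICALP*, 2018.
8. M. Garg, F. Hommelsheim, A. Lindermayr. Optimal online weighted connectivity augmentation. arXiv:2610.42046, 2026.
9. M. Garg, A. Subramanian. Online connectivity augmentation. arXiv:2606.18160, 2026.
10. M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.*, 1995.
11. A. Gupta, R. Krishnaswamy, R. Ravi. Online and stochastic survivable network design. *STOC*, 2009; *SIAM J. Comput.*, 2012.
12. M. Hajiaghayi, S. Seddighin. Online survivable network design with arbitrarily small connectivity loss. arXiv:2611.16521, 2026.
13. M. Imase, B. Waxman. Dynamic Steiner tree problem. *SIAM J. Discrete Math.*, 1991.
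14. K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica*, 2001.
15. Y. Long, S. Mahabadi, J. Tarnawski. Online vertex connectivity augmentation. arXiv:2611.15669, 2026.
16. K. Murota. *Discrete Convex Analysis*. SIAM, 2003.
17. J. Naor, S. W. Umboh, D. Williamson. Tight bounds for online weighted tree augmentation. *Algorithmica*, 2022.
18. S. Umboh. Online network design algorithms via hierarchical decompositions. *SODA*, 2015.

## A Proofs of Technical Claims

**Proof of Claim 1.** Write $\wedge$ and $\vee$ for the pointwise minimum and maximum. The energy is unchanged when we negate a function or add a constant to it. It also satisfies
$$\mathcal E(f\wedge g)+\mathcal E(f\vee g)\le\mathcal E(f)+\mathcal E(g). \tag{5}$$
To see this, fix an edge $xy$. The differences of $f\wedge g$ and $f\vee g$ across it lie between $f(x)-f(y)$ and $g(x)-g(y)$, and have the same sum as these two numbers. The term of the edge is a convex function of the difference, which gives (5).

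The admissible minimizers form a non-empty compact set, which is closed under $\vee$ by (5). The minimizer with the largest sum of values is therefore pointwise largest. Two linear programs find it: one minimizes the energy, and the other maximizes the sum subject to that energy.

(a) Let $a=f(u)$. The function $f\wedge(g+a)$ is admissible for $(v,R)$, because $R\subseteq R'$. The function
$$(f\vee(g+a))-a=(f-a)\vee g$$
is admissible for $(u,R')$. By (5), their energies sum to at most $\mathcal E(f)+\mathcal E(g)$, so both are minimizers. Maximality of $g$ gives $f-a\le g$.

(b) Let $a=\min\{f(u),g(v)\}$. The function $f\vee(a-g)$ is admissible for $(v,R)$, and
$$a-(f\wedge(a-g))=(a-f)\vee g$$
is admissible for $(u,R')$. Again (5) shows that both are minimizers. Maximality of $f$ gives $a-g\le f$. ∎

**Proof of Claim 2.** Let $\rho=\rho_{v,R}$ and $d=W/j$, where $\mu_{k-j+1}(v,R)>d$.

(a) By duality and integrality of minimum-cost flow,
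$$\mathcal E(\rho)=\max_{q\ge0}\ \bigl(qd-\delta_q(v,R)\bigr).$$
The marginal costs are non-decreasing, so the maximum is attained at some $q\le k-j$. Take $q$ optimal paths, directed from $v$ to $R$. The numbers $d(\rho(y)-\rho(x))-c_e$ over their directed edges $e=(x,y)$ sum to $qd-\delta_q(v,R)=\mathcal E(\rho)$.

Each of these numbers is at most the term of $e$ in $\mathcal E(\rho)$, and all terms of $\mathcal E(\rho)$ are non-negative. Hence equality holds on every path edge, and every other edge has energy zero. In particular, $\rho$ is non-decreasing along each path.

Truncation does not increase the difference across any edge. So edges outside the paths contribute nothing to $\mathcal E(f)$, and each path contributes at most $d(b-a)$. Thus
$$\mathcal E(f)\le(k-j)\,d\,(b-a)=(kd-W)(b-a).$$

(b) Let $F$ be the set of edges of the given paths across which $f$ changes. Each has an endpoint with $\rho<b$. As the paths are edge-disjoint,
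$$kd(b-a)\le\sum_{xy\in F}d\,|f(x)-f(y)|\le c(F)+\mathcal E(f).$$
Part (a) now gives $c(F)\ge W(b-a)$. ∎
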